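\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.4cm]{geometry}
\newcommand\C{\mathbb C}
\newcommand\M{\mathfrak M}
\newcommand\Z{\mathfrak Z}
\newcommand\V{\mathcal V}
\newcommand\W{\mathcal W}
\newcommand\e{\varepsilon}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Tor{Tor}
\DeclareMathOperator\Rep{Rep}
\DeclareMathOperator\tr{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\title{Quiver varieties and vanishing cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that the affine Nakajima quiver varieties of type ADE with a given framing fill out
the critical locus of one polynomial of degree $h+1$ on a vector space, and that the sheaf of
vanishing cycles of this polynomial is Nakajima's perverse sheaf. We deduce a product formula
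for equivariant integrals over quiver varieties, and a geometric proof of the cyclic symmetry
of multidegrees that underlies the level 1 quantum Knizhnik--Zamolodchikov equation.
\end{abstract}
\maketitle

\section{Introduction}
The link between quiver varieties and quantum integrable systems is most concrete when the
varieties are given by equations in a vector space. In type $A_{k-1}$ such equations come from
the isomorphism of Mirkovi\'c and Vybornov \cite{MV}, the simplest being $X^k=0$.
Building on \cite{DFZJ,RTVZ}, Zinn-Justin \cite{ZJ} used them to relate multidegrees of tensor
product quiver varieties to the quantum Knizhnik--Zamolodchikov ($q$KZ) equation with step
$(k+1)\hbar$. He noted that this description exists only in type A, and that the cyclic part of
the $q$KZ equation had no geometric proof. Our starting point is that $X^k=0$ is the critical
locus of $\tr X^{k+1}$, a function whose degree is the step.

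We show that the same happens for every Dynkin diagram of type ADE and every framing $w$.
The union $\M_0(w)$ of the affine quiver varieties is the critical locus of a
quasi-homogeneous polynomial $P$ of degree $h+1$, where $h$ is the Coxeter number.
Unlike the usual presentation by a tripled quiver, this one involves neither a gauge group nor
a dimension vector $v$. Nevertheless $P$ remembers all the smooth quiver varieties
$\pi:\M(v,w)\to\M_0(w)$, since its sheaf of vanishing cycles is
\[
\bigoplus_v\pi_*\C_{\M(v,w)}[\dim\M(v,w)].
\]
In particular the graded space underlying any standard module of an ADE Yangian is the reduced
cohomology of a single Milnor fibre.

Here is the closest earlier work. Lusztig \cite{Lu} mapped quiver varieties to representations
of an associative algebra, and this map is an embedding in finite type \cite{MOV}. The graded
analogue is studied in \cite{LP,KeS}, where generators and relations are counted by means of the
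derived category of the quiver. Potentials also occur in the deformation theory of matrix
factorizations of simple singularities (see \cite{Is} for the deformation spaces). They were
computed in examples in \cite{HLL,KO}, and some of them were recognized in \cite{KO} as the coset
potentials of \cite{LVW}. Recently Sheshmani \cite{Sh} used explicit local potentials in types
$A$ and $D_4$ to evaluate Behrend functions. The critical cohomology and motivic invariants of
$\tr X^{k+1}$ are computed in \cite[\S4.7]{KoS} and \cite{DM}. None of these computations of
potentials is used below.

In section 2 we recall quiver varieties and Lusztig's algebra. In section 3 we construct the
potential, by an argument which is uniform in the Dynkin diagram. In section 4 we compute its
vanishing cycles. Section 5 contains the product formula and the cyclicity relation.
Examples are worked out in appendix~\ref{app}.

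\section{Quiver varieties}
\subsection{Definition}
Let $Q$ be an orientation of an ADE Dynkin diagram with $r$ vertices. Its double has arrows
$\alpha,\alpha^*$ for $\alpha\in Q$. We put $\alpha^{**}=\alpha$, and $s(\alpha)=1$,
$s(\alpha^*)=-1$ for $\alpha\in Q$. Let $F$ be the path algebra of the double, paths being composed
like maps, and $R$ the span of the trivial paths $e_a$. {\em Arrows have degree $1/2$.} Set
\[
\theta=\sum_\alpha s(\alpha)\,\alpha\alpha^*,\qquad \Pi=F/(\theta).
\]
We write $\bar f$ for the class of $f$ in the preprojective algebra $\Pi$, and use two facts:
\begin{itemize}
\item[(P1)] $\Pi e_a$ is finite-dimensional. Its socle is simple, lies in the top degree $h/2-1$,
and is supported at the vertex $\nu(a)$, where $\nu$ is an involution \cite{BBK}.
\item[(P2)] $\Pi=R+[\Pi,\Pi]$ \cite{MOV}.
\end{itemize}

Let $V,W$ be $R$-modules of dimension vectors $v,w$. Consider triples $(B,i,j)$, where $B$ is an
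$F$-module structure on $V$, and $i:W\to V$, $j:V\to W$ are $R$-linear. For $t=\sum t_ae_a\in R$
impose
\begin{equation}\label{eq:mom}
ij=\theta(B)-t .
\end{equation}
A triple is stable if $\ker j$ contains no nonzero submodule. The quotient of the stable solutions
by $G_v=\prod GL(V_a)$ is $\M^t(v,w)$. At $t=0$ we drop the superscript, and we also have the affine
quotient $\M_0(v,w)$ and the union $\M_0(w)$ of these over all $v$. We need the following results of
Nakajima (\cite{N98}; \cite[\S3.3, Thm.~7.3.5, Prop.~15.3.2]{N01}).
\begin{itemize}
\item[(N1)] The $\M^t(v,w)$ form a smooth family of symplectic varieties, projective over the family of
affine quotients, and empty for all but finitely many $v$. The variety $\M_0(w)$ has finitely many
symplectic strata $S=\M_0^{reg}(v,w)$, the loci of free closed orbits. Over each of them
$\pi:\M(v',w)\to\M_0(w)$ is a topological fibre bundle. The integral cohomology of $\M(v,w)$ and of the
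fibres of $\pi$ is free and even.
\item[(N2)] The complex $\mathcal P=\bigoplus_v\pi_*\C_{\M(v,w)}[\dim\M(v,w)]$ is perverse, and equal to
$\bigoplus_S IC(\overline S)\otimes E_S$. Here $E_S$ is the irreducible representation of highest weight
$\sum_a(w_a\varpi_a-v_a\alpha_a)$, in terms of fundamental weights and simple roots.
\end{itemize}

\subsection{Lusztig's algebra}
Regard the $t_a$ as variables of degree 1, and let $A=\C[t_1,\ldots,t_r]$. Lusztig's algebra is the
$A$-algebra $L=(R\oplus F)\otimes A$. Elements of the second summand are written $[f]$, and
\[
[f][g]=[f(\theta-t)g],\qquad \deg[f]=\deg f+1 .
\]
Its specialization at $t$ is $L_t$. A solution of \eqref{eq:mom} makes $W$ an $L_t$-module, with $[f]$
acting by $jf(B)i$.

Choose paths forming a basis of $\Pi$. Let $T$ be the path algebra over $A$ of the quiver with the same
vertices as $Q$ and one arrow $x_f$, of degree $\deg f+1$, for each chosen path $f$. Let $T_+$ be the
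ideal generated by the arrows. The map
\[
p:T\to L,\qquad x_f\mapsto[f],
\]
is surjective, by induction on the length of paths. Call $J\subset T_+$ its kernel. The scheme
$\Rep(L_t,W)$ is cut out by $J$ in the vector space
\[
\V=\bigoplus_{a,b}\Hom\big(e_a\Pi e_b,\ \Hom(W_b,W_a)\big).
\]
A scalar $\tau$ will stand for $t=\tau\sum e_a$.

\begin{proposition}\label{prop:rep}
The reduced scheme of $\Rep(L_0,W)$ is $\M_0(w)$. For $\tau\ne0$ there is an isomorphism of schemes
$\Rep(L_\tau,W)\cong\bigsqcup_v\M^\tau(v,w)$. The map from the family of the $\M^\tau(v,w)$, $\tau\in\C$,
to $\V\times\C$ is proper.
\end{proposition}
\begin{proof}
Let $\Lambda$ be the path algebra of the framed quiver modulo $ij=\theta-t$, and $e$ the sum of the
idempotents of the framing vertices. The paths not containing $ij$ form a basis of $\Lambda$, so
$e\Lambda e=L_t$. The right $L_t$-module $\Lambda e$ is generated by $e$ and the $fi$, with $f$ a chosen
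path. Hence every finite-dimensional $L_t$-module $W$ extends to a finite-dimensional $\Lambda$-module,
namely $\Lambda e\otimes_{L_t}W$. Since $\M_0(v,w)\to\V$ is a closed embedding \cite{MOV}, the first
claim follows.

For $t=\tau\neq0$ the algebra $\Lambda/\Lambda e\Lambda=F/(\theta-\tau)$ is finite-dimensional. On it
$\theta$ acts with trace zero, being a sum of commutators, so this algebra is zero. Thus all solutions of
\eqref{eq:mom} are stable, and $\Lambda$ is Morita equivalent to $L_\tau$. A Morita equivalence matches
flat families of modules over any commutative base, which gives the second claim.

The map from the family of affine quotients to $\V\times\C$ commutes with contracting $\C^\times$-actions,
and its fibre over the origin is one point. So it is finite, and (N1) gives the last claim.
\end{proof}

\section{The potential}
For $\W\in T/[T,T]$ and an arrow $x$, let $\partial_x\W\in T$ be the cyclic derivative. The partial
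derivatives of the function $\tr\W$ on $\V$ are the matrix entries of the $\partial_x\W$.

\begin{theorem}\label{thm:pot}
There is a homogeneous $\W\in T/[T,T]$ of degree $h+1$ whose cyclic derivatives generate $J$.
Consequently, for every $w$, the polynomial $P_t=\tr\W$ on $\V$ has critical scheme $\Rep(L_t,W)$.
The reduced critical locus of $P_0$ is $\M_0(w)$. For $\tau\ne0$ the function $P_\tau$ is Morse--Bott,
with critical locus $\bigsqcup_v\M^\tau(v,w)$.
\end{theorem}

By Prop.~\ref{prop:rep} only the first sentence needs proof. We find a class in the cyclic homology of
the derived preprojective algebra, show that it is nondegenerate, and take its Chern--Simons form.

\subsection{The derived preprojective algebra}
Let $D$ be obtained from $F$ by adding a loop $\e_a$ at each vertex, of degree 1 and homological degree 1.
Put $\e=\sum\e_a$ and $d\e=\theta$. The homology groups $H_n=H_n(D)$ are graded bimodules over $H_0=\Pi$.
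The next lemma is known (cf.\ \cite{He}), but we need the maps in its proof.

\begin{lemma}\label{lem:H}
The left module $H_ne_a$ is isomorphic to $\Pi e_{\nu^n(a)}$, with generator in degree $nh/2$, and
similarly on the right. In particular $H_n$ lies in degrees from $nh/2$ to $(n+1)h/2-1$.
\end{lemma}
\begin{proof}
Let $E$ be the span of the arrows of the double, and $D_+$ that of the nonempty words. Sorting words by
their first letter gives an exact sequence of complexes $0\to E\otimes_RD\to D_+\to\e D\to0$, hence an
exact sequence
\begin{equation}\label{eq:first}
E\otimes_RH_{n+1}\to H_{n+1}\to H_n\to E\otimes_RH_n\to H_n .
\end{equation}
The third map is $m\mapsto\sum s(\alpha)\,\alpha\otimes\alpha^*m$. For $n=0$ the last three terms begin a
projective resolution of the right module $R$. For general $n$, exactness therefore says that
$\Tor_1^\Pi(R,H_n)=0$, so $H_n$ is projective. It also identifies $H_{n+1}/EH_{n+1}$ with the socle of
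$H_n$, shifted in degree by 1. Now use (P1) and induction. Reversing words and exchanging
$\alpha\leftrightarrow\alpha^*$ gives the statement on the right.
\end{proof}

\subsection{Cyclic words}
Let $C$ be the quotient of $D$ by supercommutators, and $\partial_\e:C_n\to D_{n-1}$ the cyclic
derivative. The proof below counts cyclic words, as is done for $\Pi$ in \cite{EE}.

\begin{lemma}\label{lem:C}
\begin{enumerate}
\item If $Y\in C$ is a cycle, then $\partial_\e Y$ is a cycle whose class commutes with $\Pi$.
\item There is a cycle $Z\in C_3$ of degree $h+1$ such that $e_a\partial_\e Z$ generates $H_2e_a$ for all $a$.
\item $H_2(C)$ vanishes in degree $h$. In degree $k<h$, the map $\partial_\e:H_2(C)\to H_1$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
Call the letters $\e_a$ and $\alpha^*$ ($\alpha\in Q$) special. Since $Q$ is a tree, a closed word of degree
$k$ has exactly $k$ special letters. For $k\geq1$ let $N_k$ be spanned by cyclic words of degree $k$ with one
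special letter marked, which we write first. Each term of $\theta$ has one special letter, which inherits the
mark, so $N_k$ is a complex. Let $\gamma$ move the mark to the next special letter, with the Koszul sign.
Summing over all marks identifies the degree $k$ part of $C$ with the $\gamma$-invariants of $N_k$.

The words with a marked $\alpha^*$ form a subcomplex. Write $(H_n)_\alpha=e_aH_ne_b$ for
$\alpha\in e_aFe_b$, and indicate degrees by superscripts. We get a long exact sequence
\begin{equation}\label{eq:les}
\bigoplus_{\alpha\in Q}(H_n)^{k-\frac12}_\alpha\to H_n(N_k)\to\bigoplus_a(e_aH_{n-1}e_a)^{k-1}
\to\bigoplus_{\alpha\in Q}(H_{n-1})^{k-\frac12}_\alpha .
\end{equation}
The last map is $m\mapsto(m\alpha-\alpha m)_\alpha$. On invariants the middle one is $\partial_\e$. So
$\partial_\e Y$ commutes in homology with all $\alpha\in Q$. Exchanging the roles of $\alpha$ and $\alpha^*$
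proves (1). The injectivity in (3) also follows, as $H_2$ vanishes in degrees less than $h$.

Let $M$ be the adjacency matrix of $Q$. Counting words with signs, the Euler characteristic of $N_k$ is
$\tr\Phi^k$, where $\Phi=(M^T-1)(1-M)^{-1}$. This is a Coxeter transformation, so it has order $h$ and no
eigenvalue 1. Also $\tr\Phi=(r-1)-r=-1$, since $N_1$ is spanned by the $\alpha^*\alpha$ and the $\e_a$.
Put $l=\gcd(q,k)$. The words fixed up to sign by $\gamma^q$ are the $u^{k/l}$ with $u$ a word of $N_l$, and
each contributes to the supertrace the homological sign of $u$. Thus
\begin{equation}\label{eq:str}
\operatorname{str}(\gamma^q\mid N_k)=\tr\Phi^{\gcd(q,k)} .
\end{equation}

Take $k=h$. By Lemma~\ref{lem:H}, only $H_1$ is nonzero in degree $h-1$, and every $H_n$ vanishes in degree
$h-\frac12$. So $N_h$ has homology only in homological degree 2. As $\Phi$ is an integer matrix of order $h$,
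we have $\tr\Phi^{\gcd(q,h)}=\tr\Phi^q$. The invariants thus have dimension
$\frac1h\sum_{q=1}^h\tr\Phi^q=0$. This proves (3).

Take $k=h+1$. Only $H_2$ is nonzero in degrees $h$ and $h+\frac12$. Its degree $h$ part has a basis
$z_a\in e_aH_2e_a$. For $\alpha\in e_aFe_b$, the space $(H_2)_\alpha^{h+1/2}$ is a line, spanned by $\alpha z_b$
and also by $z_a\alpha$. So the last map of \eqref{eq:les} is a map $\C^r\to\C^{r-1}$ with one equation for
each edge, in which both ends have a nonzero coefficient. Since $Q$ is a tree, it is surjective, and its kernel
is spanned by a vector with no zero coordinate. The homology of $N_{h+1}$ is therefore a line in homological
degree 3. By \eqref{eq:str}, $\gamma$ has supertrace $-1$, so it fixes this line pointwise. This proves (2).
\end{proof}

\subsection{Duality between generators and relations}
Write $z=\partial_\e Z=\sum f_0\,\e f_1\,\e f_2$ with $f_i\in F$. The equation $dz=0$ reads
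\begin{equation}\label{eq:dz}
\sum f_0\theta f_1\,\e f_2=\sum f_0\,\e f_1\theta f_2 .
\end{equation}
The map $\Delta:D_n\to\Pi\otimes_RD_{n-1}$, $f\e m\mapsto\bar f\otimes m$ for $f\in F$, is a map of
$F$-bimodules which anticommutes with $d$. So we obtain $\Delta z=\sum\bar f_0\otimes m$ in
$\Pi\otimes_RH_1=\bigoplus_a\Pi e_a\otimes e_aH_1$, and a linear map
\[
\kappa:\Pi^*\to H_1,\qquad \kappa(\xi)=\sum\xi(\bar f_0)\,f_1\e f_2 .
\]

\begin{lemma}\label{lem:kappa}
The map $\kappa$ is an isomorphism of bimodules, and $H_2(C)$ vanishes in all degrees $\le h$.
\end{lemma}
\begin{proof}
The class of $z$ commutes with $\Pi$, so $\sum\alpha\bar f_0\otimes m=\sum\bar f_0\otimes m\alpha$ for every
arrow $\alpha$. This says that $\kappa$ is right linear.

For an arrow $\beta$ define $\nabla:F\to\Pi\otimes F$ by $\nabla f=\sum\bar{f'}\otimes f''$, summed over the
decompositions $f=f'\beta f''$. Then
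$\nabla(f_0\theta f_1)=\nabla(f_0)\theta f_1+\bar f_0\nabla(\theta)f_1$. Apply $\nabla$ to the factor in front
of $\e$ in \eqref{eq:dz}. We get
\[
s(\beta)\sum\big(\bar f_0\otimes\beta^*f_1\e f_2-\bar f_0\beta^*\otimes f_1\e f_2\big)
=-(1\otimes d)\sum\nabla(f_0)\,\e f_1\e f_2 .
\]
The right side is a boundary, so $\kappa$ is left linear.

The socle of the left module $\Pi^*$ is spanned by the functionals $e_a^*$ dual to the $e_a$. Now
$\kappa(e_a^*)\in e_aH_1e_a$ is the image of $e_az$ under the map $H_2\to H_1$ of \eqref{eq:first}. It is
nonzero because $e_az\notin EH_2$. Hence $\kappa$ is injective on the socle, and so injective. It is bijective
since $\dim H_1=\dim\Pi$.

Elements of $H_1$ commuting with $\Pi$ now correspond to traces on $\Pi$. By (P2) these are spanned by the
$e_a^*$, whose images have degree $h-1$. By Lemma~\ref{lem:C}, the part of $H_2(C)$ of degree $k<h$ embeds in
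the space of such elements of degree $k-1$, so it is zero. Degree $h$ was treated there.
\end{proof}

\subsection{The Chern--Simons form}
Deform $D\otimes A$ by $d\e=\theta-t$. The differential of $C\otimes A$ is $d_0+d_1$, with $d_1$ linear in $t$.
Starting from $Z_0=Z$, we can solve $d_0Z_l=-d_1Z_{l-1}$ with $Z_l$ of degree $l$ in $t$: the right side is a
$d_0$-cycle with coefficients in $C_2$ of degree $h+1-l\le h$, so Lemma~\ref{lem:kappa} applies. We obtain a
homogeneous cycle over $A$. Write it as
\[
\tfrac13\sum\e f_0\,\e f_1\,\e f_2,\qquad\text{with $\sum f_0\otimes f_1\otimes f_2$ cyclically symmetric.}
\]
At $t=0$ this agrees with the previous notation. Put $f\circ g=f(\theta-t)g$. In $C_2$ we have
$\e f\e g=-\e g\e f$, and the differential of our cycle is $\sum\e f_0\,\e(f_1\circ f_2)$. Its vanishing means that
\begin{equation}\label{eq:sym}
\sum f_0\otimes(f_1\circ f_2)\ \text{ is a symmetric tensor.}
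\end{equation}

Choose a homogeneous $A$-linear map of $R$-bimodules $\sigma:F\otimes A\to T_+$ with $p\sigma(f)=[f]$. Its
curvature $\omega(f,g)=\sigma(f)\sigma(g)-\sigma(f\circ g)$ lies in $J$. Following Quillen's construction of
Chern--Simons forms \cite{Qu}, define
\begin{equation}\label{eq:W}
\W=\sum\Big(\tfrac13\,\sigma(f_0)\sigma(f_1)\sigma(f_2)-\tfrac12\,\sigma(f_0)\sigma(f_1\circ f_2)\Big).
\end{equation}
It has degree $h+1$. By cyclic symmetry and \eqref{eq:sym},
\begin{equation}\label{eq:dW}
\partial_x\W=\sum\sigma(f_0)''\,\omega(f_1,f_2)\,\sigma(f_0)'\in J,
\end{equation}
where we also sum over the decompositions $\sigma(f_0)'\,x\,\sigma(f_0)''$ of the monomials of $\sigma(f_0)$.

It remains to see that these elements generate $J$. As $L$ is free over $A$, reduction modulo the $t_a$ takes
$J$ to the kernel of $p$ at $t=0$. By the graded Nakayama lemma we may therefore set $t=0$ and work modulo
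$J'=T_+J+JT_+$.

The map $f\e g\mapsto\omega(f,g)$ from $D_1$ to $J/J'$ kills boundaries, because
\[
\omega(f\circ g,k)-\omega(f,g\circ k)=\sigma(f)\omega(g,k)-\omega(f,g)\sigma(k).
\]
The induced map $\bar\omega:H_1\to J/J'$ is onto. Indeed $p$ identifies $T_+/T_+^2$ with $F/F\theta F$, so
$J\subset T_+^2$. Any $y\in J$ is then congruent modulo $J'$ to some $\sum\sigma(f)\sigma(g)$, and $p(y)=0$ gives
$\sum f\theta g=0$. So $\sum f\e g$ is a cycle with image $y$.

Finally, the part of $\sigma(f_0)$ linear in the arrows is $\bar f_0$. So \eqref{eq:dW} gives
$\partial_x\W\equiv\bar\omega\kappa(x^*)$ modulo $J'$, where the $x^*$ form the dual basis of $\Pi^*$.
These elements span $J/J'$ by Lemma~\ref{lem:kappa}. Theorem~\ref{thm:pot} is proved.\qed

\section{Vanishing cycles}
Fix $w$ and put $n=\dim\V$. The perverse sheaf of vanishing cycles of $P_0$ is \cite[Ex.~VIII.13]{KaS}
\[
\varphi=\big(R\Gamma_{\{\operatorname{Re}P_0\ge0\}}\C_\V\big)\big|_{P_0^{-1}(0)}[n].
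\]
It is supported on the critical locus $\M_0(w)$. Our main result is the following.

\begin{theorem}\label{thm:main}
There is an isomorphism of perverse sheaves
\[
\varphi\ \cong\ \bigoplus_v\pi_*\C_{\M(v,w)}[\dim\M(v,w)]\ =\ \bigoplus_SIC(\overline S)\otimes E_S .
\]
In particular $\varphi$ is semisimple, and for all $k$,
\[
\widetilde H^{\,n-1+k}\big(P_0^{-1}(1)\big)\cong\bigoplus_vH^{\dim\M(v,w)+k}\big(\M(v,w)\big).
\]
\end{theorem}

The last formula is the stalk at the origin, by homogeneity. Its right side, summed over $k$, is the space
of a standard module of the Yangian \cite{Va}.

For $\tau\ne0$ the vanishing cycles of $P_\tau$ are local systems on the $\M^\tau(v,w)$, and we want to let
$\tau\to0$. For a general family this is not legitimate, as $P_\tau(x)=\tau x$ shows. We justify it by a Thom
condition. Morse theory then filters $\varphi$, and a parity argument splits the filtration.

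\subsection{The Thom condition}
\begin{lemma}\label{lem:thom}
Let $X$ lie in a stratum $S$ of $\M_0(w)$. Suppose that $(X_l,t_l)\to(X,0)$, and that scalar multiples of the
covectors $dP_{t_l}(X_l)\in\V^*$ converge to $\zeta$. Then $\zeta$ vanishes on the tangent space of $S$ at $X$.
\end{lemma}
\begin{proof}
Take a path $f\in e_aFe_b$ and $c\in\Hom(W_a,W_b)$. The Hamiltonian vector field of the invariant function
$\tr(c\,jf(B)i)$ is, up to sign,
\[
\delta i=fic,\qquad\delta j=-cjf,\qquad\delta\alpha^*=s(\alpha)\sum_{f=f'\alpha f''}f''\,icj\,f' .
\]
These functions generate the coordinate ring of $\M_0(w)$, so these fields span the tangent space of $S$.

Now treat $c$ as a new arrow. We have $\delta\theta=[f,icj]=\delta(ij)$, so $\delta$ induces an $A$-linear
derivation $L\to LcL=Le_b\otimes_Ae_aL$. Lift it, arrow by arrow, to a derivation $\delta:T\to TcT$. Then
$\delta J\subset JcT+TcJ$. The lift defines a polynomial vector field $\xi$ on $\V$, depending on $t$, whose
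value at $(X,0)$ is the Hamiltonian vector.

Modulo commutators we have $\delta\W=\sum_x\delta(x)\,\partial_x\W=cg$, with $g\in J$. We claim that $g\in J^2$.
Let $y$ be an arrow of $T$, and let primes refer to decompositions $u=u'yu''$. Then
\[
\sum g''c\,g'=\partial_y(\delta\W)=\delta(\partial_y\W)+\sum_x(\delta x)''\,(\partial_x\W)\,(\delta x)'
\ \in\ JcT+TcJ .
\]
So $g$ is killed by the map $J/J^2\to L\otimes\Pi\otimes L$, $g\mapsto\sum_y\sum g'\otimes y\otimes g''$. Here
$\Pi$ stands for the $A$-span of the arrows, and tensor products are over $R\otimes A$. But this map is
injective. It is the identification of $J/J^2=\Tor_1^T(L,L)$ with the kernel of
$L\otimes\Pi\otimes L\to L\otimes L$, given by the resolution
$0\to T\otimes\Pi\otimes L\to T\otimes L\to L\to0$, which is projective because $L$ is free over $A$.
The claim follows.

Hence $\langle dP_t,\xi\rangle=\tr(cg)$ lies in the square of the ideal generated by the partial derivatives of
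$P_t$ along $\V$. Near $(X,0)$ it is $O(|dP_t|^2)$. Since $dP_{t_l}(X_l)\to0$, we get
$\langle\zeta,\xi(X,0)\rangle=0$.
\end{proof}

\subsection{Morse theory}
On $Y=\V\times[0,\infty)$ put $g(X,\tau)=\operatorname{Re}P_\tau(X)$. By homogeneity, the critical values of
$g(\cdot,\tau)$ for $\tau>0$ are $c_1\tau^{h+1}<\cdots<c_m\tau^{h+1}$, with constants $c_k$. Choose
$c_{m+1}>c_m$, and set
\[
U_k=\{g<c_k\tau^{h+1}\},\qquad K_k=R\Gamma_{Y\setminus U_k}\C_Y[n].
\]
The cohomology of $K_k$ on an open set $O$ is $H^{*+n}(O,O\cap U_k)$, and there are natural maps $K_{k+1}\to K_k$.

Let $\mathcal M$ be the union of the $\M^\tau(v,w)$ over all $v$ and $\tau\ge0$. It is a manifold with boundary
$\bigsqcup_v\M(v,w)$, and the map $\pi:\mathcal M\to Y$ is proper. Over $\tau>0$ this map identifies $\mathcal M$
with the fibrewise critical locus. Let $\mathcal M_k$ be the union of the components on which $g=c_k\tau^{h+1}$.

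By the Morse--Bott lemma, the restriction of $K_k$ to the interior of $\mathcal M_k$ is $\mathcal L_k[d]$. Here $d$
is the complex dimension of the relevant $\M^\tau(v,w)$, and $\mathcal L_k$ is the orientation sheaf of the negative
normal bundle, whose real rank is $n-d$. The derived direct image of $\mathcal L_k$ in $\mathcal M_k$ is its
extension as a local system. Adjunction therefore gives a morphism $K_k\to\pi_*\mathcal L_k[d]$. It factors through
the cone of $K_{k+1}\to K_k$, since $K_{k+1}$ vanishes on the interior of $\mathcal M_k$.

\begin{lemma}\label{lem:morse}
Along $\M_0(w)\times\{0\}$:
\begin{enumerate}
\item restriction to $\tau=0$ is an isomorphism $K_1\to\varphi$;
\item $K_{m+1}$ vanishes;
\item $\operatorname{Cone}(K_{k+1}\to K_k)\to\pi_*\mathcal L_k[d]$ is an isomorphism for $1\le k\le m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathbb B\subset\V$ be a closed ball centred at a point of $\M_0(w)$. All sets involved are semialgebraic.
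So for every small enough radius, $\partial\mathbb B$ is transverse to all strata and to the manifold
$\{g(\cdot,0)=0\}\setminus\M_0(w)$, and $\mathbb B\cap\{g(\cdot,0)\le0\}$ is homeomorphic to a cone.

There are $\eta,\tau_0>0$ such that, at points of $\partial\mathbb B\times[0,\tau_0]$ with $|g|\le\eta$, the unit
conormal of $\partial\mathbb B$ is not a limit of multiples of $d_Xg$. Otherwise, by compactness, it would be such
a limit at a point with $\tau=g=0$. Outside $\M_0(w)$ this contradicts transversality to $\{g(\cdot,0)=0\}$. On a
stratum it contradicts transversality to that stratum, by Lemma~\ref{lem:thom}. Shrink $\eta$ so that
$\mathbb B\cap\{g(\cdot,0)<\eta\}$ retracts by deformation onto the cone. Then shrink $\tau_0$ so that
$|c_k|\tau_0^{h+1}<\eta$ for all $k$.

By Ehresmann's theorem, the map $(g,\tau)$ on $O=\mathbb B\times[0,\tau_0)$ is a fibre bundle over the part of the
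strip $|g|\le\eta$ lying off the curves $g=c_k\tau^{h+1}$, $k\le m$. The sets $O$ form a basis of neighbourhoods,
so it suffices to compare cohomology on them. An open subset of $O$ keeps its homotopy type if we remove its points
on $\partial\mathbb B$ or on $\tau=0$. All sets below are intersected with $O$.

(1) The set $U_1$ retracts fibrewise onto $\{g\le-\eta\}$, which is a product over $[0,\tau_0)$. So the pair
$(O,U_1)$ has the cohomology of its fibre at $\tau=0$.

(2) Over $\tau>0$, the inclusion of $U_{m+1}$ in $\{g<\eta\}$ is a homotopy equivalence. The latter set is a product
over $[0,\tau_0)$, with contractible fibre. So $H^*(O,U_{m+1})=0$.

(3) For $\tau>0$, every conormal vector of a critical manifold is a limit of multiples of $d_Xg$, by the Morse--Bott
property. So the critical manifolds are transverse to $\partial\mathbb B$. In the range $|g|\le\eta$, the restriction
of $g$ to $\partial\mathbb B$ has no critical point outside them. Morse--Bott theory thus applies on $\mathbb B$, with
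tubular neighbourhoods compatible with the boundary. It identifies $H^{*+n}(U_{k+1},U_k)$ with
$H^{*+d}(\mathcal M_k\cap\pi^{-1}O,\mathcal L_k)$, by restriction to a neighbourhood of the critical manifold and the
Thom isomorphism. This is the map in the statement.
\end{proof}

\subsection{Splitting}
The local systems $\mathcal L_k$ have monodromy $\pm1$. They are trivial on the boundary, since
$H^1(\M(v,w),\mathbb Z/2)=0$ by (N1). By Lemma~\ref{lem:morse} and proper base change, $\varphi$ is therefore an
iterated extension of perverse sheaves whose direct sum is $\mathcal P$. It remains to show that
$\Ext^1(\mathcal P,\mathcal P)=0$. For this it is enough that
$\Ext^1(\iota^*\mathcal P,\iota^!\mathcal P)=0$ for each inclusion $\iota$ of a stratum $S$.

By (N1) and (N2), the cohomology sheaves of $\iota^*\mathcal P$ are local systems in even degrees $\le-\dim S$, and
the one in degree $-\dim S$ is constant. Dually, those of $\iota^!\mathcal P$ lie in even degrees $\ge-\dim S$, and
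the lowest is constant. So the group in question is a sum of copies of $H^1(S,\C)$.

The boundary of $S=\M_0^{reg}(v,w)$ has complex codimension at least 2, so $H^1(S)=IH^1(\overline S)$. This is a
summand of $H^1(\M(v,w))=0$. Theorem~\ref{thm:main} is proved.\qed

\section{Equivariant volumes}
As in \cite{ZJ}, choose an ordered basis of $W$ whose $i$th vector lies in $W_{m_i}$, $i=1,\ldots,N$. The diagonal
torus acts with equivariant parameters $z_i$, and a further $\C^\times$ scales the triples $(B,i,j)$ with weight
$\hbar/2$. The weights of $\V$ are the
\[
\chi=(\deg f+1)\hbar+z_i-z_j,
\]
where $1\le i,j\le N$ and $f$ runs over the chosen basis of $e_{m_i}\Pi e_{m_j}$.

\subsection{A product formula}
\begin{theorem}\label{thm:prod}
Let $y_1,y_2,\ldots$ be the equivariant Chern roots of the tangent bundle. With integrals defined by localization,
\[
\sum_v\int_{\M(v,w)}\prod_k\big((h+1)\hbar-y_k\big)=\prod_\chi\frac{(h+1)\hbar-\chi}{\chi}\,.
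\]
\end{theorem}
\begin{proof}
Let the torus act on the fibres of $T^*\V$ with weights $(h+1)\hbar-\chi$. We compute the multidegrees of the
characteristic cycles of the two sides of Theorem~\ref{thm:main}.

For each scalar $u$, the graph of $u\,dP_0$ is invariant and has multidegree $\prod_\chi((h+1)\hbar-\chi)$. Its flat
limit as $u\to\infty$ is the normal cone of the critical scheme, which is the characteristic cycle of $\varphi$
\cite{Gi,Be}.

Let $M=\M(v,w)$. The characteristic cycle of $\pi_*\C_M[\dim M]$ is the direct image in $T^*\V$ of the localized Euler
class of the section $d\pi^*$ of the bundle $T^*M$ on $M\times\V^*$ \cite[\S9.4]{KaS}. The section is invariant once
$T^*M$ is twisted by the weight $(h+1)\hbar$. So this cycle has multidegree
$\prod_\chi\chi\cdot\int_M\prod_k((h+1)\hbar-y_k)$.
\end{proof}

\subsection{Cyclicity}
Let $\mathfrak n\subset\V$ be the subspace where all matrices are strictly upper triangular. Then
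$\Z^{m_1,\ldots,m_N}=\M_0(w)\cap\mathfrak n$ is the affine tensor product variety. In type A it is the one considered
in \cite[\S3.3]{ZJ}. Let $\Psi^{m_1,\ldots,m_N}$ be the vector of multidegrees in $\mathfrak n$ of its components of
maximal dimension.

\begin{theorem}\label{thm:cyc}
There is a matrix $\rho$ with integer entries such that
\[
\Psi^{m_2,\ldots,m_N,m_1}\big(z_2,\ldots,z_N,z_1+(h+1)\hbar\big)=\rho\,\Psi^{m_1,\ldots,m_N}(z_1,\ldots,z_N).
\]
\end{theorem}
\begin{proof}
We apply an elementary form of dimensional reduction (cf.\ \cite{Da}) in two ways. Consider the space $\mathcal E$ of
triples $(X,u,u')$. Here $X\in\Z^{m_2,\ldots,m_N}$ fills the rows and columns $2,\ldots,N$ of an element of $\V$, while
$u$ and $u'$ are the off-diagonal entries of the first row and of the first column. Let $b(X;u,u')$ be the part of
$P_0$ bilinear in $u,u'$. In the weights of $u'$, replace $z_1$ by $z_1+(h+1)\hbar$. Then $b$ is invariant under the
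torus. By Theorem~\ref{thm:pot},
\[
\Z^{m_1,\ldots,m_N}=\{(X,u):b(X;u,\cdot)=0\},\qquad
\Z^{m_2,\ldots,m_N,m_1}=\{(X,u'):b(X;\cdot,u')=0\}.
\]
Let $\mathcal E_1,\mathcal E_2\subset\mathcal E$ be the preimages of these two sets.

The complement of $\mathcal E_1$ is a vector bundle over $\{(X,u):b(X;u,\cdot)\ne0\}$, and $\{b=1\}$ is an affine
subbundle. Moreover $\{b\ne0\}\cong\C^\times\times\{b=1\}$, with trivial torus action on the first factor. So
restriction from $\mathcal E\setminus\mathcal E_1$ to $\{b\ne0\}$ is an isomorphism of equivariant Chow groups. By
excision, the classes on $\mathcal E$ that come from $\mathcal E_1$ are exactly those which vanish on $\{b\ne0\}$.
The same holds for $\mathcal E_2$.

Push forward to the ambient vector space. The Chow groups of $\mathcal E_1$ and $\mathcal E_2$ then have the same image
in $\mathbb Z[z_1,\ldots,z_N,\hbar/2]$. The lowest degree part of this ideal is spanned over $\mathbb Z$ by the
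multidegrees of the top-dimensional components of $\mathcal E_1$, and also by those of $\mathcal E_2$. These are the
entries of the two vectors in the statement.
\end{proof}

The shift in the cyclicity relation is thus the degree of the potential. The argument shows that $\rho$ is constant,
but does not compute it.

\section{Conclusion}
We have replaced the collection of ADE quiver varieties with a given framing by one polynomial, which has their union
as critical locus and their cohomology as vanishing cohomology. We leave three questions open.
\begin{itemize}
\item The isomorphism of Theorem~\ref{thm:main} depends on choices, and we have not determined the monodromy. We
expect it to be conjugate, up to a scalar, to the action of the principal element of order $h+1$. Together with
A'Campo's theorem on Lefschetz numbers, this would explain why standard modules have quantum dimension 1 at the
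corresponding root of unity \cite{N20}.
\item We expect $\W$ to agree with the effective superpotentials of \cite{HLL,KO} after a change of variables.
\item Theorem~\ref{thm:main} suggests a comparison between matrix factorizations of $P_0$ and coherent sheaves on the
$\M(v,w)$, and a $K$-theoretic form of Theorem~\ref{thm:prod}.
\end{itemize}

\appendix
\section{Examples}\label{app}
Throughout, $t=0$ and $\hbar=1$.

{\em Type $A_2$.} Let $\alpha\in e_1Fe_2$ and $\beta=\alpha^*$, so that $d\e_1=\alpha\beta$ and $d\e_2=-\beta\alpha$.
One may take
\[
Z=\tfrac12\e_1^3\alpha\beta+\e_1^2\alpha\e_2\beta+\e_1\alpha\e_2^2\beta+\tfrac12\e_2^3\beta\alpha .
\]
Call $x_1,x_2,u,u'$ the arrows of $T$ attached to $e_1,e_2,\alpha,\beta$. Choose
$\sigma((\alpha\beta)^k)=x_1^{k+1}$, $\sigma((-\beta\alpha)^k)=x_2^{k+1}$, $\sigma(\alpha\beta\alpha)=x_1u$ and
$\sigma(\beta\alpha\beta)=u'x_1$. Then \eqref{eq:W} gives
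\[
\W=\tfrac14x_1^4-\tfrac14x_2^4+x_1uu'+x_2u'u .
\]
For $w=(1,1)$ the $\M(v,w)$ are six points and the resolved $A_2$ singularity. With $z=z_1-z_2$, the surface has
equivariant volume $3/(\frac94-z^2)$, first Chern class 1 and Euler characteristic 3. Theorem~\ref{thm:prod} reads
\[
6+(4^2-4)\,\frac{3}{\frac94-z^2}+3=3^2\,\frac{\frac{25}4-z^2}{\frac94-z^2}\,.
\]

{\em Type $A_3$, framed at the middle vertex.} In \cite[App.~A]{ZJ} this variety is described by matrices $A,B$ of
degrees $1,2$ subject to $A^3+AB+BA=B(A^2+B)=(A^2+B)B=0$. These relations come from the potential
$\frac15A^5+A^3B+AB^2$ of degree 5. Indeed its derivatives are
\[
\partial_B=A^3+AB+BA,\qquad\partial_A=A\,\partial_B+B(A^2+B)=\partial_B\,A+(A^2+B)B .
\]

{\em Type $E$, one-dimensional framing.} At a minuscule vertex, $P_0$ has an isolated critical point. Its variables
have degrees $1,4$ for $E_6$ and $1,5,9$ for $E_7$, as in \cite{LVW}, and the Milnor numbers are 27 and 56. At the
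adjoint vertex of $E_8$ the degrees are $1,6,10,15$. The $\M(v,w)$ are then 240 points and the resolved $E_8$
singularity, of volume $1/30$ and Euler characteristic 9. Theorem~\ref{thm:prod} reads
\[
240+\frac{31^2-31}{30}+9=280=\frac{30}{1}\cdot\frac{25}{6}\cdot\frac{21}{10}\cdot\frac{16}{15}\,.
\]

\end{document}
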